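\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist{noitemsep}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Pp}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Ee}{\mathcal E}
\newcommand{\Kout}{K_{\mathrm{out}}}
\newcommand{\defini}{\textbf}

\title{Strict monotonicity of percolation thresholds\\ under essential enhancements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We settle the question, left open by Balister, Bollob\'as and Riordan when they found a gap in the Aizenman--Grimmett theorem, of whether every essential enhancement strictly lowers the percolation threshold $p_c$. The answer is yes for site percolation on $\Z^d$ in every dimension $d\geq2$, and for bond percolation on every unimodular quasi-transitive graph with $p_c<1$. It is no for site percolation on some periodic lattices.

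Behind these results is an exact criterion, valid for site percolation on all unimodular quasi-transitive graphs with $p_c<1$: an increasing enhancement lowers $p_c$ if and only if it can join two infinite clusters containing rays that are arbitrarily far apart. The proof does not try to rearrange every pivotal configuration. It shows instead that those which resist rearrangement carry a small fraction of the total weight.
\end{abstract}

\section{Introduction}

In Bernoulli site percolation on an infinite graph $G$, each vertex is open with probability $p$, independently of the others. The connected components formed by the open vertices are the \defini{clusters}, and the \defini{critical parameter} $p_c$ is the threshold above which infinite clusters exist. We refer to \cite{grimmett,lp} for background. Since $p_c$ can rarely be computed, much of what is known about it takes the form of comparisons between models. A coupling often gives a weak inequality at once. Deciding whether it is strict is harder, and the standard tool is the method of enhancements of Aizenman and Grimmett \cite{ag}, which was preceded by work of Menshikov \cite{menshikov}.

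\paragraph{Setting of \cite{ag}} An \emph{enhancement} is a translation-invariant rule that inspects the configuration near a vertex and opens some further vertices or edges there. It is applied at each vertex independently with probability $s$. It is \emph{essential} if there is a configuration with no doubly infinite open path in which a single application creates one.

\medskip
The main statement of \cite{ag} is that an essential enhancement lowers $p_c$ for every $s>0$; see also \cite[Section 3.3]{grimmett}. Its proof rests on a combinatorial lemma: near any pivotal vertex, the configuration can be rearranged so that the enhancement becomes pivotal. In 2014, Balister, Bollob\'as and Riordan \cite{bbr} showed that this lemma is false. They proved a substitute for bond percolation on $\Z^d$ and for site percolation on the square, triangular and cubic lattices, and left the other cases open.

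\begin{question}[Aizenman--Grimmett; Balister--Bollob\'as--Riordan]\label{quest:ag}
Does every essential enhancement of site percolation on $\Z^d$, $d\geq4$, strictly lower the critical parameter? Does the same hold on general lattices?
\end{question}

On the quasi-transitive graphs of Benjamini and Schramm \cite{bs}, strict inequalities have been obtained one enhancement at a time. Martineau and Severo \cite{ms} proved that $p_c$ is strictly monotone under covering maps by designing an enhancement for which the rearrangement is always possible. Their result is revisited in \cite{mpr} and extended to inhomogeneous models in \cite{lxz}. Grimmett and Li \cite{gl} used planar geometry to decide when adding the diagonals of faces lowers $p_c$.

We answer the first part of Question~\ref{quest:ag} positively (Corollary~\ref{coro:zd}) and the second negatively (Section~\ref{sec:hyp}). We also find the condition that must replace essentiality in general, and prove that it is necessary and sufficient for increasing enhancements on all unimodular quasi-transitive graphs with $p_c<1$ (Theorems~\ref{thm:main} and~\ref{thm:iff}). This class contains the Euclidean and hyperbolic lattices and all Cayley graphs with $p_c<1$.

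The difficulty is that the two open arms leading to a pivotal vertex may run side by side, and no local change need be able to pull them apart. Such configurations do exist on general lattices, so we estimate their probability. The rearrangement is possible as soon as the arms enter some thick region at distant points. Otherwise they share a long sequence of bottlenecks. At each bottleneck the second arm pays a constant price for following the first, while at $p_c$ the first arm has only subexponentially many destinations on average.

The use of differential inequalities is that of \cite{ag}, and the step in which activations are removed follows \cite{ms}. We rely on the coarse Menger theorem for two paths \cite{ahjkw,gp}, and we adapt to site percolation an estimate of Hutchcroft \cite{h16,h20}.

\section{Definitions and results}

\paragraph{Convention} The graph $G=(V,E)$ is infinite, connected and locally finite, with distance $d$. For a vertex or set $A$, we write $B_t(A)$ and $S_t(A)$ for the vertices at distance at most $t$ and exactly $t$ from $A$, and $\partial A:=S_1(A)$. Two sets \defini{touch} if their distance is at most $1$. Paths are self-avoiding, and a \defini{ray} is a one-sided infinite path. A configuration is the set $\omega\subset V$ of open vertices, and $G[\omega]$ is the subgraph it induces. Unless stated otherwise, percolation means \emph{site} percolation and $p_c=p_c(G)$.

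\medskip
We fix a group $\Gamma$ of automorphisms of $G$ that is \defini{quasi-transitive}, meaning that it has finitely many orbits on $V$. It is \defini{unimodular} if $|\Gamma_xy|=|\Gamma_yx|$ whenever $x$ and $y$ are in the same orbit, where $\Gamma_x$ is the stabiliser of $x$. This holds if $\Gamma$ acts freely, and also if $G$ is amenable \cite[Chapter 8]{lp}.

An \defini{enhancement} of range $r\geq1$ assigns to each vertex $x$ and configuration $\omega$ a graph $F_x(\omega)$ whose vertices lie in $B_r(x)$ and whose edges need not belong to $E$. We require that $F_x(\omega)$ depends only on $\omega\cap B_r(x)$, and that $F_{gx}(g\omega)=gF_x(\omega)$ for $g\in\Gamma$. It is \defini{increasing} if $F_x(\omega)\subset F_x(\omega')$ whenever $\omega\subset\omega'$.

Given a set $\alpha\subset V$ of \defini{activated} vertices, the vertex set of the enhanced graph $G[\omega,\alpha]$ consists of $\omega$ and the vertices of the $F_x(\omega)$, $x\in\alpha$. Its edges are those of these $F_x(\omega)$ and the edges of $G$ between its vertices. Under $\Pp_{p,s}$, the sets $\omega$ and $\alpha$ are independent Bernoulli subsets of $V$ with densities $p$ and $s$. An enhancement is called
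\begin{itemize}
\item \defini{effective} if for every $s\in(0,1]$ there is $p_s<p_c$ such that, for all $p\in(p_s,1]$, the graph $G[\omega,\alpha]$ has an infinite cluster with positive $\Pp_{p,s}$-probability;
\item \defini{essential} if there are a configuration $\omega$, a finite set $\alpha$ and two rays of $G[\omega]$ that lie in distinct clusters of $G[\omega]$ but in the same cluster of $G[\omega,\alpha]$;
\item \defini{strongly essential} if, for every $D$, these data can be chosen so that the two rays are at distance at least $D$ from each other.
\end{itemize}
An enhancement that is essential in the sense of \cite{ag} is essential in our sense. Indeed, two disjoint rays in the same cluster of $G[\omega]$ would give a doubly infinite path in $G[\omega]$.

\begin{theorem}\label{thm:main}
Assume that $\Gamma$ is unimodular and that $p_c<1$. Then every strongly essential enhancement is effective.
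\end{theorem}

The enhancement need not be increasing in Theorem~\ref{thm:main}. When it is, the converse holds as well.

\begin{theorem}\label{thm:iff}
Assume that $\Gamma$ is unimodular and that $p_c<1$. For an increasing enhancement, the following are equivalent:
\begin{enumerate}
\item it is strongly essential;
\item it is effective;
\item for some $p<p_c$, the graph $G[\omega,V]$ has an infinite cluster with positive probability.
\end{enumerate}
\end{theorem}

In two basic cases the word ``strongly'' can be dropped. The first is the original setting of \cite{ag}, with $\Gamma$ the group of translations.

\begin{coro}\label{coro:zd}
For every $d\geq2$, every essential enhancement of site percolation on $\Z^d$ is effective.
\end{coro}

The second is bond percolation on a graph $H$. This is site percolation on the line graph of $H$, and we define its enhancements through this identification.

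\begin{coro}\label{coro:bond}
Let $H$ be a graph with $p_c^{\mathrm{bond}}(H)<1$, equipped with a unimodular quasi-transitive group of automorphisms. Then every essential enhancement of bond percolation on $H$ is effective.
\end{coro}

Theorem~\ref{thm:iff} also decides when adding edges to a graph, for instance by enlarging a generating set, lowers the site threshold. For the matching graphs of planar graphs, a criterion of this kind is due to Grimmett and Li \cite{gl}.

\begin{coro}\label{coro:pairs}
Assume that $\Gamma$ is unimodular and that $p_c(G)<1$. Let $G'=(V,E')$ be a locally finite $\Gamma$-invariant graph with $E'\supset E$. Then $p_c(G')<p_c(G)$ if and only if, for every $D$, the graph $G'$ has a doubly infinite induced path that uses an edge of $E'\setminus E$ and has two tails at distance at least $D$ from each other.
\end{coro}

\paragraph{Structure of the paper} Section~\ref{sec:hyp} contains the counterexamples. In Section~\ref{sec:main}, Theorem~\ref{thm:main} is reduced to Propositions~\ref{prop:one} and~\ref{prop:many}, which concern graphs with one end and with infinitely many ends. We prove them in Sections~\ref{sec:one} and~\ref{sec:many}. The corollaries are derived in Section~\ref{sec:coro}, and Theorem~\ref{thm:iff} is proved in Section~\ref{sec:iff}.

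\section{On the hypotheses of our results}\label{sec:hyp}

In Theorem~\ref{thm:main}, ``strongly essential'' cannot be replaced by ``essential'', even on a $\Z^2$-periodic lattice. Take six vertices $a,b,c,u,v,w$ for each point of $\Z^2$, and join the vertices of type $c$ into a square lattice. In each row, with columns indexed by $i$, add the edges
\[
a_ia_{i+1},\quad b_ib_{i+1},\quad c_ia_i,\quad c_ib_i,\quad u_ia_i,\quad u_ib_{i+1},\quad v_ib_i,\quad v_ia_{i+1},\quad u_iw_i,\quad v_iw_i .
\]
This graph has $p_c<1$. Consider the enhancement that opens every activated vertex of type $w$ and does nothing else. It is increasing. It is essential in the sense of \cite{ag}: in a given row, the set $\{u_0,v_0\}\cup\{a_i,b_i:i\leq0\}$ consists of two rays that do not touch, and opening $w_0$ joins them.

We claim that a finite induced path $P$ with both endpoints of type $c$ contains no vertex of type $w$. Suppose that $P$ contains $w_i$, hence $u_i$ and $v_i$. Since $P$ is induced, the next two vertices are either $a_i,b_i$ or $b_{i+1},a_{i+1}$. By symmetry we may assume the former, and then $P$ avoids $a_{i+1}$ and $b_{i+1}$. Follow each half of $P$ from $w_i$ to its first vertex of type $c$. These two vertices are $c_m$ and $c_{m'}$, in the same row as $w_i$, with $m'\leq m\leq i$. The half leading to $c_{m'}$ visits $a_m$ or $b_m$, and both are adjacent to $c_m$, which lies on the other half. This contradiction proves the claim.

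So the enhancement creates no new connection between vertices of type $c$. For $p<1$, almost surely every row has columns arbitrarily far to the left and to the right in which $a_i$ and $b_i$ are both closed. Every infinite enhanced cluster then contains infinitely many vertices of type $c$. Hence the enhancement is not effective.

\medskip
Unimodularity cannot be removed either. Let $G$ be the $3$-regular tree and $\Gamma$ the stabiliser of an end, so that each vertex has one parent and two children. Let the enhancement at $x$ join the two children of $x$ by an edge if both are open. This is increasing and strongly essential. An induced ray of the enhanced graph that crosses such an edge avoids $x$. From then on it can only descend along edges of the tree. So an infinite enhanced cluster contains an open ray of the tree, and the enhancement is not effective.

\medskip
Our proof does not establish the combinatorial conjecture made in \cite{bbr} for $\Z^d$; it avoids the need for it. It also uses that $p$ is close to $p_c$, and so leaves open the following analogue of the results of \cite{ms} on the uniqueness threshold $p_u$.

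\begin{question}
Suppose that $p_u(G)<1$ and that $G$ and $G'$ satisfy the equivalent conditions of Corollary~\ref{coro:pairs}. Must $p_u(G')<p_u(G)$ hold for site percolation?
\end{question}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We use the Harris and BK inequalities and Russo's formula \cite{grimmett}, and the mass-transport principle \cite[Chapter 8]{lp}. Let $\chi(p)$ be the maximum over $x$ of the expected size of the cluster of $x$. For $p<p_c$, it is finite and connection probabilities decay exponentially, while $\chi(p_c)=\infty$; see \cite{av}. A quasi-transitive graph contains a doubly infinite geodesic and has one, two or infinitely many ends. With two ends, $p_c=1$. With infinitely many ends it is nonamenable, and there is $t$ such that every ball of radius $t$ has at least three infinite complementary components. We also need the following result.

\begin{theorem}[Coarse Menger theorem for two paths \cite{ahjkw,gp}]\label{thm:menger}
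There is an absolute integer $c_0\geq1$ with the following property. Let $X$ and $Y$ be sets of vertices in a finite graph and let $D\geq1$. Either there are two paths from $X$ to $Y$ at distance at least $D$ from each other, or some ball of radius $c_0D$ meets every path from $X$ to $Y$.
\end{theorem}

By \defini{local modification} we mean the following fact. If every configuration in $\mathcal A$ can be turned into one in $\mathcal A'$ by changing $\omega$ on a fixed set of $m$ vertices, then $\Pp(\mathcal A)\leq C^m\Pp(\mathcal A')$, uniformly for $p$ in
\[
I:=[p_c/2,(1+p_c)/2].
\]

Until the end of Section~\ref{sec:many}, we work under the hypotheses of Theorem~\ref{thm:main}, with a fixed strongly essential enhancement. We first extract a finite pattern from it.

\begin{lemma}\label{lem:pattern}
For every $D\geq2$, there are finite sets $\omega_0\subset Z$ and $\alpha_0$, and rays $R_1,R_2\subset V\setminus Z$ starting at vertices $u_1,u_2$, such that $d(R_1,R_2)\geq D$ and:
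\begin{enumerate}[label=(\roman*)]
\item $B_r(\alpha_0)\subset Z$;
\item no vertex outside $Z\cup\{u_1,u_2\}$ has a neighbour in $\omega_0$;
\item $u_1$ and $u_2$ are connected in $G[\omega_0\cup\{u_1,u_2\},\alpha_0]$, but not in $G[\omega_0\cup\{u_1,u_2\}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\omega$, $\alpha_0$ and rays $R_1',R_2'$ at distance at least $D$, as in the definition. By taking shortcuts, we may assume that the rays are induced. Let $B$ be a finite set containing $B_r(\alpha_0)$ and a path of $G[\omega,\alpha_0]$ between the starting points of the rays. Let $R_i$ be a tail of $R_i'$ that does not touch $B$, and let $u_i$ be its first vertex. Set
\[
\omega_0:=(\omega\cap B)\cup(R_1'\setminus R_1)\cup(R_2'\setminus R_2),\qquad Z:=(B\cup B_1(\omega_0))\setminus\{u_1,u_2\}.
\]
The tails avoid $Z$ because the rays are induced and do not touch each other. Properties (i) and (ii) hold by construction. Property (iii) holds because $\omega_0\cup\{u_1,u_2\}$ is a subset of $\omega$ that agrees with $\omega$ on $B$ and contains the initial segments of both rays.
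\end{proof}

Fix a vertex $o$ and let $K$ be its cluster in $G[\omega,\alpha]$, which may be empty. As in \cite{ab}, declare each vertex to be a \defini{ghost} with probability $h\in(0,1)$, independently of everything else. Let $T$ be the union of the set of ghosts and of $V\setminus B_L(o)$, and set
\[
\Ee:=\{K\cap T\neq\varnothing\},\qquad\theta=\theta_{h,L}(p,s):=\Pp_{p,s}(\Ee).
\]
The event $\Ee$ depends on finitely many variables and is increasing in $\alpha$. Letting $L\to\infty$ and then $h\to0$, we have $\theta\to\Pp_{p,s}(|K|=\infty)$.

\begin{prop}\label{prop:one}
Assume that $G$ has one end. There are $a\geq1$, $C<\infty$ and $\delta\in(0,1)$ such that, for all $h$ and $L$, all $p\in[p_c-\delta,p_c+\delta]$ and all $s\in(0,\delta]$,
\[
\partial_p\theta\leq C\left(s^{1-a}\,\partial_s\theta+\theta+e_L\right).
\]
Here $e_L\geq0$ depends only on $h$ and $L$, and tends to $0$ as $L\to\infty$.
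\end{prop}

\begin{prop}\label{prop:many}
Assume that $G$ has infinitely many ends. Then the enhancement is effective.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $p_c<1$, the graph does not have two ends. By Proposition~\ref{prop:many}, we may assume that it has one. By monotonicity in $s$, it suffices to treat activation densities $s_1\leq\delta$ with $s_1^a/(aC)\leq\delta$. Let $p_0\in(p_c,p_c+\delta]$ and $p(s):=p_0-s^a/(aC)$. For $0<s\leq s_1$, Proposition~\ref{prop:one} gives
\[
\frac{d}{ds}\theta(p(s),s)=\partial_s\theta-\frac{s^{a-1}}{C}\,\partial_p\theta\geq-\theta-e_L.
\]
Hence $\theta(p(s_1),s_1)\geq e^{-1}\theta(p_0,0)-e_L$. Letting $L\to\infty$ and $h\to0$, we get
\[
\Pp_{p(s_1),s_1}(|K|=\infty)\geq e^{-1}\,\Pp_{p_0,0}(|K|=\infty)>0.
\]
As $p_0$ varies, this covers every $p\in(p_c-s_1^a/(aC),p_c]$. For $p>p_c$ there is nothing to prove.
\end{proof}

\section{Proof of Proposition~\ref{prop:one}}\label{sec:one}

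\subsection{Routing two distant arms through the pattern}

Since $G$ is quasi-transitive and has one end, for each $t$ there is $f(t)\geq t$ with the following \emph{detour property}. For every vertex $w$, a walk whose endpoints lie outside $B_{f(t)}(w)$ can be changed inside $B_{f(t)}(w)$ so as to avoid $B_t(w)$. Indeed, for some $t'>t$ the sphere $S_{t'}(w)$ lies in the infinite component of $V\setminus B_t(w)$. Any two of its vertices are then joined by a path of bounded length avoiding $B_t(w)$, which can replace the part of the walk between its first and last visits to $S_{t'}(w)$.

Set $\kappa:=2c_0$ and $\rho:=f(\kappa)$. Fix the pattern given by Lemma~\ref{lem:pattern} for $D=2\kappa+1$, and let $a:=|\alpha_0|\geq1$. Choose $k_0$ such that every ball of radius $k_0$ contains a $\Gamma$-translate of $Z\cup\{u_1,u_2\}$. Finally, set
\[
\rho':=f(k_0+2\rho),\qquad\ell:=\rho'+100\rho.
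\]

\begin{lemma}\label{lem:route}
Let $A=\{b_0,\dots,b_j\}$ with $d(b_i,b_{i+1})\leq\ell$ for all $i<j$. Let $g\in\Gamma$ satisfy $g(Z\cup\{u_1,u_2\})\subset B_{k_0}(b_0)$. Let $x,y\in S_\ell(A)$ with $d(x,y)>6\rho$. Then there are two non-touching paths from $\{x,y\}$ to $\{gu_1,gu_2\}$ inside the set
\[
Y:=(B_{\ell-1}(A)\cup\{x,y\})\setminus gZ.
\]
\end{lemma}

\begin{proof}
We apply Theorem~\ref{thm:menger} with $D=2$ to the graph induced on $Y$. Its balls are contained in balls of $G$. So it suffices to find, for each vertex $w$, a walk in $Y$ from $\{x,y\}$ to $\{gu_1,gu_2\}$ that avoids $B_\kappa(w)$.

For $v\in\{x,y\}$ and $i\in\{1,2\}$, we build a walk $P_{v,i}$ in $Y$ from $v$ to $gu_i$. Let $S:=S_{\rho'+1}(b_0)$.
\begin{itemize}
\item The first part follows a geodesic from $v$ to a nearest point $b_m$ of $A$, and then geodesics to $b_{m-1},\dots,b_0$. It stops at its first visit to $S$.
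\item The third part is the segment of $gR_i$ up to its first visit to $S$, traversed backwards.
\item The second part joins the other two within $B_{\rho'+1}(b_0)\setminus B_{k_0+2\rho}(b_0)$. It exists by the detour property, applied to a walk through $b_0$.
\end{itemize}
After its first $2\rho$ steps, $P_{v,i}$ stays at distance less than $\ell-2\rho$ from $A$.

If $d(w,A)\geq\ell-\rho$, then $B_\kappa(w)$ can meet $P_{v,1}$ only during these first steps, which forces $d(w,v)\leq3\rho$. This cannot hold for both $v=x$ and $v=y$.

If $d(w,b_0)\leq k_0+\rho$, then $B_\kappa(w)$ misses the first two parts of each walk. It also misses one of $gR_1$ and $gR_2$, since their distance exceeds $2\kappa$.

In the remaining case, $B_\rho(w)$ is contained in $Y$ and contains neither $x$ nor $gu_1$. We then apply the detour property to $P_{x,1}$.
\end{proof}

\subsection{Counting the destinations of one arm}

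This subsection concerns ordinary percolation. Let $m_0:=1+\max_x|B_{12\rho}(x)|$. For integers $n,k$ and vertices $b,z$, let $Q_{n,k}(b,z)$ be the event that there are vertices $b_0=z,b_1,\dots,b_n=b$ with $d(b_j,b_{j+1})\leq\ell$, and pairwise disjoint open paths $\pi_0,\dots,\pi_{n-1}$, such that:
\begin{itemize}
\item each $\pi_j$ has at most $k$ vertices, and at most $m_0$ of the $\pi_j$ are empty;
\item each non-empty $\pi_j$ ends at $b_j$, and if it has fewer than $k$ vertices, then it starts at a neighbour of $b_{j+1}$.
\end{itemize}
This event is increasing and depends on finitely many vertices.

\begin{lemma}\label{lem:count}
For every $\varepsilon>0$ there is $k$ such that, for all large $n$,
\[
\max_b\sum_z\Pp_{p_c}(Q_{n,k}(b,z))\leq e^{\varepsilon n}.
\]
\end{lemma}

Only vertices $z\in B_{n\ell}(b)$ contribute. The lemma is therefore trivial if $G$ has subexponential growth, and a reader interested in $\Z^d$ may move on to Section~\ref{sec:pivotal}. For exponential growth we need the following estimate. It is due to Hutchcroft \cite{h20} for bond percolation on transitive graphs, and we adapt his argument, which builds on \cite{akn,h16}. Write $K_x$ for the cluster of $x$ in $G[\omega]$.

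\begin{lemma}\label{lem:tail}
If $G$ has exponential growth, there are $C,\beta>0$ such that $\Pp_{p_c}(|K_x|\geq t)\leq Ct^{-\beta}$ for all $x$ and all $t\geq1$.
\end{lemma}

\begin{proof}
The event depends on finitely many vertices, so it suffices to prove the bound uniformly for $p\in[p_c/2,p_c)$. All clusters are then finite. Call a cluster \emph{marked} if it contains a ghost. Let $N_x$ be the number of marked clusters of $G[\omega\setminus\{x\}]$ adjacent to $x$; it is independent of the state of $x$. Write $\langle\cdot\rangle$ for the average over orbit representatives $x$ with the positive weights of the mass-transport principle.

Let each vertex $x$ of a marked cluster send mass $1/|K_x|$ to every vertex of $\partial K_x$. This gives
\[
\Big\langle\E\Big[\mathbf 1_{\{K_x\text{ marked}\}}\frac{|\partial K_x|}{|K_x|}\Big]\Big\rangle=(1-p)\langle\E N_x\rangle.
\]
Also $\Pp(K_x\text{ marked})\leq p\,(h+\Pp(N_x\geq1))$. With $\Sigma_x:=|\partial K_x|/(1-p)-|K_x|/p$, we deduce that
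\[
\langle\Pp(N_x\geq2)\rangle\leq\langle\E N_x-\Pp(N_x\geq1)\rangle\leq h+\Big\langle\E\Big[\mathbf 1_{\{K_x\text{ marked}\}}\frac{\Sigma_x}{|K_x|}\Big]\Big\rangle.
\]
If a non-empty $K_x$ is explored one vertex at a time, then $\Sigma_x$ is the value of a centred random walk with bounded steps after at most $C|K_x|$ steps. By the maximal form of Azuma's inequality,
\[
\Pp(|K_x|=t,\ |\Sigma_x|>t^{2/3})\leq Ce^{-ct^{1/3}}.
\]
Moreover $|\Sigma_x|\leq C|K_x|$, and a cluster of size $t$ is marked with probability at most $\min(1,ht)$. Since $\min(1,ht)\,t^{-1/3}\leq h^{1/3}$, it follows that $\Pp(N_x\geq2)\leq Ch^{1/3}$ for every $x$.

Suppose that $d(x,y)\leq m$ and that $K_x$ and $K_y$ are distinct and marked. Open the vertices of a geodesic from $x$ to $y$ one by one. The vertex $v$ that merges the two clusters satisfies $N_v\geq2$. Let $\mu_x:=\Pp(K_x\text{ marked})$. Local modification and the Harris inequality give
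\begin{equation}\label{eq:marked}
\mu_x\mu_y\leq\Pp_p(x\leftrightarrow y)+C^{m+1}h^{1/3}.
\end{equation}

Let $\tau(m):=\min\{\Pp_p(x\leftrightarrow y):d(x,y)\leq m\}$. By the Harris inequality,
\[
\tau(m)^j\leq\tau(jm)\leq\chi(p)/|B_{jm}(o)|.
\]
Letting $j\to\infty$ gives $\tau(m)\leq e^{-\gamma m}$, where $\gamma>0$ is the exponential growth rate of $G$. Apply \eqref{eq:marked} to a minimising pair, with $m=\lfloor c\log(1/h)\rfloor$ for a small $c>0$. All the $\mu_x$ are comparable, by quasi-transitivity and the Harris inequality, so $\mu_x\leq Ch^\beta$ for some $\beta>0$. Taking $h=1/(t+1)$ concludes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
We may assume that $G$ has exponential growth. Given paths $\pi_j$ as in the definition of $Q_{n,k}$, let $t_j:=\lfloor\log|\pi_j|\rfloor$, where $|\pi_j|$ is the number of vertices, and let $t_j:=0$ if $\pi_j$ is empty. Given $b$, there are at most $C^n$ sequences $(b_j)$. By the BK inequality and Lemma~\ref{lem:tail}, the contribution to our sum of the case $\sum_jt_j\geq\lambda n$ is at most
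\[
C^n\sum_{\sum_jt_j\geq\lambda n}\ \prod_jCe^{-\beta t_j}\leq(C')^ne^{-\beta\lambda n/2}.
\]
We fix $\lambda$, independently of $k$, so that this is at most $1$.

Let $\eta\in(0,p_c/2)$. Choose an integer $t_*$ with $\eta\sum_{t=1}^{t_*}1/t\geq\lambda$, and let $k:=\lceil e^{t_*}\rceil$. In the remaining case, we have
\[
\sum_{t\geq1}|\{j:t_j\geq t\}|=\sum_jt_j<\lambda n,
\]
so some $t\leq t_*$ satisfies $|\{j:t_j\geq t\}|\leq\eta n/t$. Keep the non-empty paths $\pi_j$ with $t_j<t$. They have fewer than $k$ vertices, so they lead from a neighbour of $b_{j+1}$ to $b_j$. Replace all the others by geodesics from $b_{j+1}$ to $b_j$. We obtain a path from $b$ to $z$ with at most $N$ vertices, of which at most $m$ are closed, where
\[
N:=(e^t+\ell)n+1,\qquad m:=\ell(\eta n/t+m_0)+1.
\]

Let $q:=\eta e^{-t}$. Independently, close each open vertex with probability $q/p_c$ and open each closed vertex with probability $q$. The result is percolation with parameter $p_c(1-q)<p_c$, and our path is open in it with conditional probability at least $(1-q/p_c)^Nq^m$. So the contribution of this value of $t$ is at most
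\[
\chi(p_c(1-q))\,(1-q/p_c)^{-N}q^{-m}\leq C(\eta)\exp\big(C\eta(1+\log(1/\eta))\,n\big),
\]
where the constant in the exponent does not depend on $\eta$. It remains to sum over $t\leq t_*$ and to take $\eta$ small.
\end{proof}

\subsection{Free and jammed pivotal vertices}\label{sec:pivotal}

Let $p\in I$ and $s\leq1/2$. Call $z$ \defini{pivotal} if changing its state in $\omega$ changes whether $\Ee$ occurs. Call it \defini{$s$-pivotal} if changing its state in $\alpha$ does. By Russo's formula,
\[
\partial_p\theta\leq\Pi:=\sum_z\Pp(z\text{ is pivotal})<\infty,\qquad\partial_s\theta=\sum_x\Pp(x\text{ is $s$-pivotal}).
\]
Let $n$ and $k$ be integers to be chosen at the end, and set $M:=(n+1)\ell+k+4r$. Constants denoted by $C$ may depend on $n$ and $k$, but not on $p,s,h,L$. The constants $c_1$ and $C_1$ depend on none of these six parameters.

Call $z$ \defini{clean} if $B_M(z)$ contains neither $o$, nor a vertex of $T$, nor an activated vertex. In that case, let $W:=B_{M-r}(z)$. The enhancement adds no vertex in $W$, the edges at vertices of $W$ are edges of $G$, and the states in $W$ have no influence on what is added elsewhere. Call $z$ a \defini{contact} if it is clean, closed and pivotal. Then $\Ee$ fails, and $z$ has a neighbour in $K$ and a neighbour connected to $T$.

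\paragraph{Step 1: reduction to contacts} We claim that, if $(1-s)^{|B_M(z)|}\geq1/2$ for all $z$, then
\begin{equation}\label{eq:step1}
\Pi\leq C(\partial_s\theta+\theta+e_L)+C_1\sum_z\Pp(z\text{ is a contact}).
\end{equation}
The vertices $z\in B_M(o)$ contribute at most $C\theta$ to $\Pi$. Let $z$ be another pivotal vertex. At the cost of a constant factor, give it the state for which $\Ee$ fails. Then $K$ contains no ghost. Moreover $K$ meets $B_{4r}(z)$, since the state of $z$ affects only the vertices in $B_{2r}(z)$ and the edges at them.

Consequently, the case where $B_M(z)$ contains a ghost contributes at most
\[
C\,\E\big[h|K|(1-h)^{|K|}\mathbf 1_{\{|K|<\infty\}}\big]\leq C\,\Pp(K\text{ contains exactly one ghost})\leq C\theta.
\]
The case where $B_M(z)\not\subset B_L(o)$ contributes at most $Ce_L$, where
\[
e_L:=\sup\{t(1-h)^t:t\geq(L-M-4r)/2r\}.
\]

In all other cases, deactivate the vertices of $B_M(z)$ one by one. Suppose that, for one of the two states of $z$, the event $\Ee$ ceases to hold along the way. We have then found an $s$-pivotal vertex in $B_M(z)$. As $s\leq1/2$, deactivating a vertex does not decrease the weight of a configuration, so this case contributes at most $C\partial_s\theta$. Otherwise $z$ is clean and pivotal in the final configuration. This has probability at most
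\[
(1-s)^{-|B_M(z)|}(1-p)^{-1}\,\Pp(z\text{ is a contact}),
\]
which proves \eqref{eq:step1}.

\paragraph{Step 2: free contacts} Let $z$ be a contact. Let $\gamma$ be a shortest path in $K$ from $o$ to a neighbour of $z$, with ties broken according to a fixed order. Set $b_0:=z$, and for $0\leq j<n$ define
\[
\Lambda_j:=B_\ell(\{b_0,\dots,b_j\}),\qquad b_{j+1}:=\text{the first vertex of $\gamma$ in }\Lambda_j.
\]
All of these sets lie in $W$. The vertex $b_{j+1}$ is at distance exactly $\ell$ from $\{b_0,\dots,b_j\}$, so the $b_j$ are pairwise at distance at least $\ell$. For $j\geq1$, the vertex $b_{j+1}$ is not in $\Lambda_{j-1}$, since it would then equal $b_j$. Thus $d(b_j,b_{j+1})=\ell$ for all $j$, and $\gamma$ visits $b_n,\dots,b_1$ in this order.

A \defini{red entry} of $\Lambda_j$ is a vertex of $\Lambda_j$ that is joined to $o$ by a path of $G[\omega,\alpha]$ with no other vertex in $\Lambda_j$. A \defini{green entry} is defined in the same way, with $T$ in place of $o$. Entries of both colours exist. They are open and lie in $S_\ell(\{b_0,\dots,b_j\})$, and $b_{j+1}$ is a red entry. We call the contact $z$ \defini{free} if some $\Lambda_j$ has a red entry $x$ and a green entry $y$ with $d(x,y)>6\rho$. Otherwise we call it \defini{jammed}.

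Suppose that $z$ is free, with $j,x,y$ as above. Close all the vertices of $\Lambda_j$ except $x$ and $y$. Then open $g\omega_0$ and the two paths given by Lemma~\ref{lem:route}. The vertices we have just opened have no neighbour outside $\Lambda_j$. By (ii) and (iii) of Lemma~\ref{lem:pattern}, they do not connect $x$ to $y$, so $\Ee$ still fails. By (i) and (iii), $\Ee$ holds once $g\alpha_0$ is activated. Activating its vertices one by one, we find an $s$-pivotal vertex in $B_M(z)$ after at most $a-1$ activations. Therefore
\begin{equation}\label{eq:step2}
\sum_z\Pp(z\text{ is a free contact})\leq Cs^{1-a}\,\partial_s\theta.
\end{equation}

\paragraph{Step 3: jammed contacts} For a vertex $b$, let $U:=B_{12\rho}(b)$. Let $\mathcal N_b$ be the event that $\Ee$ fails if all of $U$ is closed and holds if all of $U$ is open. On this event, opening the vertices of $U$ one by one produces a pivotal vertex. By local modification,
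\begin{equation}\label{eq:near}
\sum_b\Pp(\mathcal N_b)\leq C_1\Pi,
\end{equation}
after increasing $C_1$ if necessary. Let $\mathcal J(z,b)$ be the event that $z$ is a jammed contact and $b_n=b$. We claim that, for some $c_1\in(0,1)$,
\begin{equation}\label{eq:step3}
\Pp(\mathcal J(z,b))\leq(1-c_1)^{n-1}\,\Pp(\mathcal N_b)\,\Pp_p(Q_{n,k}(b,z)).
\end{equation}

We may assume that $d(b,z)\leq n\ell$, so that $U\subset W$. Condition on $\alpha$, on the ghosts, and on $\omega$ outside $W$, and assume that $z$ is clean. We are left with independent site percolation on $W$, attached to a fixed exterior graph. We reveal it in three stages.

\emph{First stage.} Explore the set $\Kout$ of vertices joined to $\{o\}\cup T$ by a path of $G[\omega,\alpha]$ that avoids $U$. This reveals no vertex of $U$, and it determines whether $\mathcal N_b$ occurs. On $\mathcal J(z,b)$, every green entry of $\Lambda_{n-1}$ is within distance $6\rho$ of $b$, and every red entry is within distance $6\rho$ of a green one. So $U$ contains all the entries of $\Lambda_{n-1}$. It follows that $\mathcal N_b$ occurs and that
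\begin{equation}\label{eq:sealed}
\Kout\cap\Lambda_{n-1}=\varnothing.
\end{equation}

\emph{Second stage.} Reveal the states in $U$, and explore the rest of $K$. This determines $\gamma$ and the vertices $b_j$. Assume that $\mathcal J(z,b)$ occurs. For $1\leq j<n$, consider the segment of $\gamma$ that starts just after $b_{j+1}$ and ends at $b_j$. Let $\pi_j$ consist of its last $k$ vertices, or of all of them if there are fewer. These are disjoint open paths of $G$ inside $W$. Discard those that meet $U$, of which there are at most $|U|$, and let $\pi_0$ be empty.

By \eqref{eq:sealed}, each remaining path ends outside $\Kout$. Since it avoids $U$, it is disjoint from $\Kout$. So $Q_{n,k}(b,z)$ is realised by vertices of $(K\cap W)\setminus(U\cup\Kout)$. This event is determined by the first two stages, and it requires $Q_{n,k}(b,z)$ to be realised by vertices that the first stage did not reveal. Given the first stage, its probability is thus at most $\Pp_p(Q_{n,k}(b,z))$.

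\emph{Third stage.} Reveal everything else. On $\mathcal J(z,b)$, for each $1\leq j<n$, the region $\Lambda_{j-1}$ has a green entry in $B_{6\rho}(b_j)$. This entry is not in $K$, because $\Ee$ fails. It is not in $\Kout$, by \eqref{eq:sealed}. It is not in $U$, because $d(b_j,b)\geq\ell>18\rho$. Since it is open, it has not been revealed in the first two stages. So each of the $n-1$ disjoint balls $B_{6\rho}(b_j)$, whose positions are already known, must contain a newly revealed open vertex. This has conditional probability at most $(1-c_1)^{n-1}$, where
\[
c_1:=\min_{p\in I}\,\min_x\,(1-p)^{|B_{6\rho}(x)|}.
\]
This proves \eqref{eq:step3}.

\paragraph{Step 4: conclusion} Combining \eqref{eq:step1}, \eqref{eq:step2}, \eqref{eq:near} and \eqref{eq:step3}, we obtain
\[
\Pi\leq C\left(s^{1-a}\partial_s\theta+\theta+e_L\right)+\Pi\cdot C_1^2(1-c_1)^{n-1}\max_b\sum_z\Pp_p(Q_{n,k}(b,z)).
\]
Choose $\varepsilon>0$ with $e^\varepsilon(1-c_1)<1$. By Lemma~\ref{lem:count}, we can choose $k$ and then $n$ so that the factor multiplying $\Pi$ on the right is at most $1/4$ at $p=p_c$. This factor is a maximum of finitely many polynomials in $p$, so it is at most $1/2$ for $|p-p_c|\leq\delta$ if $\delta$ is small. Decrease $\delta$ so that $p\in I$ and the conditions on $s$ hold. Since $\partial_p\theta\leq\Pi<\infty$, Proposition~\ref{prop:one} follows. \qed

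\section{Proof of Proposition~\ref{prop:many}}\label{sec:many}

With infinitely many ends, the detour property fails. We use finite cutsets instead, to embed a branching process in the enhanced graph.

A \defini{half-space} is a set $H\subset V$ such that $H$ and $H^c:=V\setminus H$ are infinite and are joined by finitely many edges. A \defini{collar} of $H$ is a finite connected set $F$ containing both endpoints of all these edges. Then $H\cup F$ and $H^c\cup F$ are connected, and a connected set that avoids $F$ is contained in $H$ or in $H^c$. We call this last fact the \emph{side rule}.

\begin{lemma}\label{lem:half}
Let $H$ be a half-space with collar $F$. There is $t_0$ such that, for every half-space $H'$ and all but finitely many $v\in H'$, some $g\in\Gamma$ satisfies $gF\subset B_{t_0}(v)$ and $gH\subset H'$.
\end{lemma}

\begin{proof}
We first show that $g_0H\subset H^c$ for some $g_0\in\Gamma$. Suppose not, and write $J:=H^c$. If $gF\subset J\setminus F$, then the side rule puts $H\cup F$ inside $gH$ or $gJ$. The second option is excluded, so
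\begin{equation}\label{eq:nested}
gF\subset J\setminus F\ \Longrightarrow\ gJ\subset J.
\end{equation}
Fix $x_0\in F$. For $x,y\in\Gamma x_0$, send unit mass from $x$ to $y$ if $d(x,y)\leq t$ and some $g$ satisfies $gx_0=x$ and $y\in gJ$. As $G$ is nonamenable and $J$ has finite boundary, the mass sent by $x_0$ grows exponentially in $t$.

To bound the mass it receives, consider the elements $g$ with $x_0\in gJ$ and $gx_0\in B_t(x_0)$. They give finitely many sets $gJ$. Choose $g_*$ among them with $g_*J$ maximal for inclusion, and let $g$ be another with $gF\cap g_*F=\varnothing$. We cannot have $g_*F\subset gJ$: by \eqref{eq:nested} and maximality this would give $gJ=g_*J$, and the two collars would meet. So $g_*F\subset gH$, and the connected set $gJ\cup gF$ avoids $g_*F$. It contains $x_0$, so it lies in $g_*J$. A fixed path of length at most $t+|F|$ from $x_0$ to $g_*H$ must therefore leave $gJ$, and so it meets $gF$. In all cases $gF$ meets this path or $g_*F$, which leaves $O(t)$ possibilities for $gx_0$. For large $t$, this contradicts the mass-transport principle.

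Now choose $t_0$ such that every $v$ admits some $g$ with $gF\cup gg_0F\subset B_{t_0}(v)$. Let $F'$ be a collar of $H'$. If $v\in H'$ is far from $F'$, then the connected set $(H')^c\cup F'$ avoids $gF$. By the side rule, either $gH\subset H'$, or $gg_0H\subset gH^c\subset H'$.
\end{proof}

\paragraph{The gadget} Let $t_1$ be such that every ball of radius $t_1$ has at least two infinite complementary components. Apply Lemma~\ref{lem:pattern} with $D=t_1+2$, and let $B$ be a finite connected set containing $Z\cup\{u_1,u_2\}$.

Choose $v_1\in R_1$ at distance more than $t_1+1$ from $B$. The connected set $B\cup R_2$ lies in one component of $V\setminus B_{t_1}(v_1)$. Let $Y_1$ be the union of another infinite component, of $B_{t_1}(v_1)$, and of the segment of $R_1$ from $u_1$ to $v_1$. It does not touch $R_2$. Next, choose $v_2\in R_2$ at distance more than $t_1+1$ from the connected set $B\cup Y_1$. Let $Y_2$ be the union of an infinite component of $V\setminus B_{t_1}(v_2)$ avoiding $B\cup Y_1$, of $B_{t_1}(v_2)$, and of the segment of $R_2$ from $u_2$ to $v_2$. Then $Y_1\ni u_1$ and $Y_2\ni u_2$ are connected half-spaces that avoid $Z$ and do not touch each other.

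Set $Z^+:=Z\cup\partial Y_1\cup\partial Y_2$ and $X:=Y_1^c$. Let $F$ be a collar of $X$ containing $Z^+\cup\{u_1,u_2\}$. Say that $g\in\Gamma$ is \defini{primed} if $\omega\cap gZ^+=g\omega_0$. Lemma~\ref{lem:pattern} has two consequences for a primed $g$.
\begin{enumerate}[label=(\alph*)]
\item The cluster of $gu_1$ in $G[\omega]$ is contained in $gY_1\cup g\omega_0$ and does not touch $gY_2$.
\item If $gu_1$ and $gu_2$ are open and $g\alpha_0\subset\alpha$, then they are connected in $G[\omega,\alpha]$.
\end{enumerate}

Let $\mathcal K$ be the cluster of $u_2$ in $G[\omega\cap Y_2]$. We claim that
\begin{equation}\label{eq:diverge}
\E_p|\mathcal K|\to\infty\quad\text{as }p\uparrow p_c.
\end{equation}
Every path starting in $F$ has a final segment that starts in $F$ and stays in $X$ or in $X^c$. Since $\chi(p_c)=\infty$, some vertex has a cluster of infinite expected size at $p_c$ inside one of these two half-spaces. By Lemma~\ref{lem:half}, this half-space has a translate inside the connected set $Y_2$. The Harris inequality gives $\E_{p_c}|\mathcal K|=\infty$. Then \eqref{eq:diverge} follows, because connection probabilities are left-continuous in $p$.

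\paragraph{Buds} By Lemma~\ref{lem:half}, for all but finitely many $v\in Y_2$ we can fix $g_v\in\Gamma$ with $g_vF\subset B_{t_0}(v)$ and $g_vX\subset Y_2\setminus\{u_2\}$. Let $\mathcal V$ be a maximal set of such vertices at pairwise distances greater than $2t_0$, and let $t:=2t_0+1$. The balls $B_t(v)$, $v\in\mathcal V$, cover all but finitely many vertices of $Y_2$. Call $v\in\mathcal V$ a \defini{bud} if $g_v$ is primed and $g_vu_1\in\mathcal K$.

Let $v\in\mathcal V$ be far from $Y_2^c\cup\{u_2\}$, and suppose that $\mathcal K$ meets $B_t(v)$. Follow an open path in $Y_2$ from $u_2\in g_vY_1$ to its first vertex in $B_t(v)$. It avoids $g_vF$, so it stays in $g_vY_1$. As $Y_1$ is connected, its endpoint is joined to $g_vu_1$ by a path of bounded length in $g_vY_1$. Opening that path and resetting $\omega$ on $g_vZ^+$ makes $v$ a bud. By local modification,
\begin{equation}\label{eq:buds}
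\E_p[\text{number of buds}]\geq c\,\E_p|\mathcal K|-C\qquad\text{for }p\in I.
\end{equation}

Let $v$ be a bud, and let $v'\in\mathcal V\setminus\{v\}$ satisfy $g_{v'}u_1\in\mathcal K$. The connected set $g_{v'}F$ avoids $g_vF$ and meets $\mathcal K$. By (a) and the side rule, $g_{v'}F\subset g_vY_1$. If $v'$ is also a bud, then likewise $g_vF\subset g_{v'}Y_1$. In that case the connected set $g_vX\cup g_vF$ avoids $g_{v'}F$ and so lies in $g_{v'}Y_1$. Hence the sets $g_vX$ attached to distinct buds are disjoint.

\paragraph{The branching process} Fix $s>0$ and $p\in[p_c/2,p_c]$. We may assume that $\mathcal K$ is almost surely finite. To find the buds, reveal $\omega$ on $\mathcal K$ and its neighbours, and on the sets $g_{v'}Z^+$ with $g_{v'}u_1\in\mathcal K$. By (a) and the previous paragraph, this reveals nothing in $g_vY_2$ for any bud $v$. Call a bud $v$ a \defini{child} if $g_v\alpha_0\subset\alpha$. This depends only on the activations in $g_vZ\subset g_vX\setminus g_vY_2$.

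Given the children, the configurations in their half-spaces $g_vY_2$ are therefore independent and still have the product law. We repeat the construction in each of them, translated by $g_v$. This defines a Galton--Watson process. By \eqref{eq:diverge} and \eqref{eq:buds}, its mean offspring $s^{|\alpha_0|}\,\E_p[\text{number of buds}]$ exceeds $1$ for all $p\leq p_c$ close enough to $p_c$. If it survives, then (b) shows that $u_2$ lies in an infinite cluster of $G[\omega,\alpha]$. \qed

\section{Deriving the corollaries}\label{sec:coro}

Corollaries~\ref{coro:zd} and~\ref{coro:bond} follow from Theorem~\ref{thm:main} and the next two lemmas. These lemmas separate two arms on their way \emph{out} to infinity, which is much easier than separating them on their way in.

\begin{lemma}
Every essential enhancement of site percolation on $\Z^d$ is strongly essential.
\end{lemma}

\begin{proof}
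Take $\omega$, $\alpha$ and two rays as in the definition. Choose $n$ so that $B_{n-1}(0)$ contains $B_r(\alpha)$ and a path of $G[\omega,\alpha]$ joining the starting points of the rays. Let $y_1$ and $y_2$ be the first vertices of the rays in $S_n(0)$. They are distinct and non-adjacent.

We have $\|y\|_1=\sum_e\langle y,e\rangle^+$, where $e$ ranges over the $2d$ signed unit vectors. So there are such vectors $e_1$ and $e_2$ with
\[
\langle y_1,e_1\rangle>\langle y_2,e_1\rangle^+,\qquad\langle y_2,e_2\rangle>\langle y_1,e_2\rangle^+.
\]
For integers $t,t'\geq0$, it follows that $\|y_i+te_i\|_1=n+t$ and
\[
\|(y_1+te_1)-(y_2+t'e_2)\|_1=\|y_1-y_2\|_1+t+t'.
\]
Keep $\omega$ in $B_{n-1}(0)$, open the two half-lines $\{y_i+te_i:t\geq0\}$, and close everything else. The half-lines lie in distinct clusters, they are joined by the enhancement, and their tails are arbitrarily far apart.
\end{proof}

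\begin{lemma}
Let $H$ be a quasi-transitive graph that does not have two ends. Every essential enhancement of bond percolation on $H$ is strongly essential.
\end{lemma}

\begin{proof}
We argue in $H$. The definition provides a finite $\alpha$ and two open rays in distinct clusters, which are thus vertex-disjoint. Let $B$ be a finite connected set of vertices. We take it large enough to contain the endpoints of all the edges inspected by the activated rules, and of those in an enhanced path joining the first edges of the rays. Let $x_i$ be the last vertex of the $i$-th ray in $B$, and let $R_i$ be the tail starting at $x_i$. Let $X$ be the union of $B$ and of the two initial segments.

Close all the edges not contained in $X$. It now suffices to find two disjoint rays from $x_1$ and $x_2$ that have no other vertex in $X$ and have tails arbitrarily far apart.

Suppose that $H$ has one end. Let $(y_t)_{t\in\Z}$ be a geodesic, and let $R_\pm$ be two opposite tails of it that avoid $X$. There are two disjoint finite connected sets outside $X$, each of which meets all four rays $R_1,R_2,R_+,R_-$. Form a finite graph from these two sets, from initial segments of $R_1$ and $R_2$ that meet both of them, and from the segments of $R_\pm$ up to $y_{\pm N}$. Here $N$ is so large that the vertices $y_t$ with $|t|\geq N$ avoid the other pieces. No single vertex separates $\{x_1,x_2\}$ from $\{y_N,y_{-N}\}$ in this graph. Menger's theorem gives two disjoint paths between these pairs, and we continue them along the geodesic.

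Suppose that $H$ has infinitely many ends. If $R_1$ and $R_2$ lead to different ends, we are done. Otherwise, take a ball centred on $R_1$ that avoids $X$ and has three infinite complementary components. One of them contains neither $X$ nor the common end of $R_1$ and $R_2$. Take a ray from the centre of the ball that stays in the union of the ball and this component. It has a last vertex in $R_1\cup R_2$, say in $R_i$. Diverting $R_i$ along it at that vertex gives two disjoint rays leading to different ends.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:pairs}]
Let the enhancement at an open vertex $x$ add the edges of $G'$ from $x$ to its open $G'$-neighbours. It is increasing, and $G[\omega,V]=G'[\omega]$. By Theorem~\ref{thm:iff}, it suffices to show that the condition on paths is equivalent to strong essentiality. Let $\lambda$ bound the $G$-distance between $G'$-neighbours. The two graph distances are comparable, so it does not matter which one is used in the condition.

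Given a path as in the statement, with $D$ large, cut it at an edge of $E'\setminus E$. Its two halves do not touch in $G$. Open the path, together with the $\lambda$-neighbourhoods in $G$ of two sufficiently remote tails. Each neighbourhood contains a ray of $G$. These rays are far apart, lie in distinct clusters of $G[\omega]$, and are joined using finitely many activations.

Conversely, take two rays as in the definition of strong essentiality, with $D>\lambda$, and a finite path of $G'[\omega]$ joining them. In the subgraph of $G'$ induced by these three paths, a subsequential limit of geodesics between the $n$-th vertices of the two rays is a doubly infinite induced path. It has one tail in each ray. The rays lie in distinct clusters of $G[\omega]$, so it uses an edge of $E'\setminus E$.
\end{proof}

\section{Proof of Theorem~\ref{thm:iff}}\label{sec:iff}

Theorem~\ref{thm:main} gives $1\Rightarrow2$, and $2\Rightarrow3$ is immediate. Assume that $3$ holds at some $p<p_c$, and fix $D\geq3$. Let $(y_t)_{t\in\Z}$ be a geodesic and set $o:=y_0$. Since the enhancement is increasing, the Harris inequality shows that the cluster of $o$ in $G[\omega,V]$ is infinite with positive probability.

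Almost surely, all the clusters of $G[\omega]$ are finite. Contracting each of them to a vertex gives a locally finite graph $G/\omega$. We write $d_\omega$ for its distance, and identify vertices of $G$ with their images. If $d_\omega(x,y)\leq m$, then some path of $G$ from $x$ to $y$ has at most $m+1$ closed vertices. Fix $p'\in(p,p_c)$. In the monotone coupling, that path is $p'$-open with conditional probability at least $(p'-p)^{m+1}$. Hence
\[
\Pp_p(d_\omega(x,y)\leq m)\leq(p'-p)^{-m-1}\,\Pp_{p'}(x\leftrightarrow y)\leq C(m)\,e^{-c\,d(x,y)}.
\]
By the Borel--Cantelli lemma, almost surely only finitely many pairs $i,j\geq0$ satisfy $d_\omega(y_{-i},y_j)\leq2c_0D$. So only finitely many balls of radius $c_0D$ in $G/\omega$ meet both $\{y_t:t\leq0\}$ and $\{y_t:t\geq0\}$. Their union $X$ is finite.

Fix a configuration $\omega$ with these properties in which the cluster of $o$ in $G[\omega,V]$ is infinite. Choose a vertex $v$ of this cluster that lies in an infinite component of $(G/\omega)\setminus X$. No ball of radius $c_0D$ meets every ray of $G/\omega$ starting in $\{o,v\}$. Indeed, such a ball either misses one half of the geodesic or is contained in $X$.

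For large $N$, apply Theorem~\ref{thm:menger} in the ball of radius $N+D$ around $o$ in $G/\omega$, between $\{o,v\}$ and the sphere of radius $N$. Stop the resulting paths at their first visits to this sphere. They are then at $d_\omega$-distance at least $D$. By compactness, there are two rays of $G/\omega$, from $o$ and from $v$, at distance at least $D$. Lifting them gives rays $R_1$ and $R_2$ of $G$, starting at $o$ and $v$, with
\[
d(R_1,R_2)\geq d_\omega(R_1,R_2)\geq D.
\]

Let $\omega':=\omega\cup R_1\cup R_2$. The two rays lie in distinct clusters of $G[\omega']$, since otherwise $d_\omega(R_1,R_2)\leq2$. A path from $o$ to $v$ in $G[\omega,V]$ uses only a finite set $\alpha$ of activations. As the enhancement is increasing, this path is also present in $G[\omega',\alpha]$. The enhancement is therefore strongly essential. \qed

\end{document}
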